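\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathrm E}
\newcommand{\Prob}{\mathrm P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathbf X}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\fr}{\mathrm{free}}
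\newcommand{\av}[1]{\langle #1\rangle}

\title[Fluctuations of non-Hermitian polynomials]{Global Fluctuations of the eigenvalues of non-Hermitian polynomials in real and complex Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a CLT for the complex eigenvalues of an arbitrary non-commutative polynomial in Wigner and i.i.d.\ matrices. The entries are real or complex with finite moments, and they may be discrete. The test functions are of class $H^2$ and are only required to be harmonic near finitely many points. The limiting covariance is explicit, and it depends on the pseudo-variance, the diagonal variance and the fourth cumulant of the entries.
\end{abstract}

\maketitle

\section{Introduction}

Let $\X=(X_1,\dots,X_r)$ be a family of $N\times N$ Wigner matrices and let $P$ be a non-commutative polynomial. For a function $f$ on $\C$ we write
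$$\Tr f\big(P(\X)\big)=\sum_{z\in\mathrm{sp}\,P(\X)}f(z),$$
where eigenvalues are counted with algebraic multiplicity. When $f$ is a holomorphic polynomial, this is the trace of a polynomial in $\X$, and its fluctuations are well understood. They are Gaussian and of order one. For {\sc gue} matrices they are governed by second order freeness \cite{MS06}. For Wigner matrices they were computed by Male, Mingo, P\'ech\'e and Speicher \cite{MMPS}, who extended the one-matrix result of \cite{KKP96} and found three further terms, due to the pseudo-variance, the diagonal variance and the fourth cumulant. Resolvents of self-adjoint models are treated in \cite{DMB,BCDF}.

In general $P(\X)$ is not normal and its eigenvalues fill a two-dimensional region. Traces of polynomials then do not determine them, even at first order. Belinschi, \'Sniady and Speicher \cite{BSS} conjectured that their empirical distribution converges to the Brown measure \cite{Br} of $P(\mathbf s)$, where $\mathbf s$ is a free semicircular system. After the works \cite{CGH,Han1} on Ginibre matrices, this was proved by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} for the {\sc gue}, and by Han \cite{Han2} for entries with bounded densities.

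The literature on the second order concerns particular polynomials. Rider and Vir\'ag \cite{RV} showed that the log-determinant of a Ginibre matrix converges to a Gaussian free field. Cipolloni, Erd\H os and Schr\"oder \cite{CES1,CES2} extended this to one complex or real i.i.d.\ matrix, by proving that the small singular values at two different shifts are asymptotically independent. Elliptic matrices and products of i.i.d.\ matrices have been treated for analytic test functions \cite{OR,CO}, and products also under a condition of four matching moments \cite{KOV}.

In this article we prove the CLT for every polynomial, without any density or moment matching assumption. It covers for instance $*$-polynomials in matrices of independent signs. The covariance is a sum of four terms, which are the counterparts for eigenvalues of the four terms of \cite{MMPS}. The proof does not use Dyson Brownian motion, nor a Green function comparison. It rests on the orthogonality of almost null vectors of inequivalent linear pencils, and on a bound for the least singular value that is sharp down to the scale where discreteness appears. Subharmonicity takes over below this scale.

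Section \ref{Sec:pres} contains the statements. In Section \ref{Sec:reg} we show that the determinant can be regularized without changing its fluctuations, and in Section \ref{Sec:lim} we compute the limit.

\section{Presentation of the results}\label{Sec:pres}

\subsection*{Assumptions on the matrices}

It is convenient to split each matrix into its real and imaginary parts, and to allow the resulting matrices to be dependent.

\begin{hypothesis}\label{hyp}
The matrices $X_k=N^{-1/2}(x_{k,ij})_{i,j}$ are Hermitian and satisfy $X_k^t=\theta_kX_k$, with $\theta_k=\pm1$. Thus $x_{k,ij}=\sqrt{\theta_k}\,w_{k,ij}$ for $i<j$, with $w_{k,ij}$ real. We set $w_{k,ii}=x_{k,ii}$.
\begin{enumerate}
\item The vectors $w_{ij}\in\mathbb R^r$, $i\le j$, are independent and centered, with finite moments of all orders. They have one law for $i<j$ and one law for $i=j$, both independent of $N$.
\item The covariance of $w_{12}$ is the identity, and $x_{12}$ has the same law as $\bar x_{12}$.
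\end{enumerate}
\end{hypothesis}

The last condition says that $\X$ is permutation invariant in law, as in \cite{MMPS}. Independent Wigner matrices in the sense of \cite{MMPS}, with off-diagonal entries that are not purely imaginary, are linear combinations of the members of such a family. So are real or complex i.i.d.\ matrices, as well as their adjoints and transposes.

\begin{definition}
The \emph{parameters} of $\X$ are the signs $\theta_k$, the diagonal covariance $\omega_{kl}=\E[x_{k,11}x_{l,11}]$, and the joint cumulants $k_4(k,l,k',l')$ of $(x_{k,12},\bar x_{l,12},x_{k',12},\bar x_{l',12})$.
\end{definition}

The coefficients of $P$ may be scalars or square matrices of a fixed size. We describe $P-z$ through its irreducible factors, as in \cite{HKV,Han1}. To a tuple $a=(a_0,\dots,a_r)$ of $d\times d$ matrices we attach the pencil $L_a(x)=a_0\otimes1+\sum_{k\ge1}a_k\otimes x_k$. Sums over $k$ start at $k=1$ unless otherwise indicated, and $\theta_0=1$. The adjoint, the transpose and the conjugate of $L_a(\X)$ are the pencils of the tuples
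$$a^*=(a_k^*),\qquad a^t=(\theta_ka_k^t),\qquad\bar a=(\theta_k\bar a_k).$$

\begin{definition}\label{def:atom}
\begin{enumerate}
\item The tuple $a$ is an \emph{atom} if $(a_1,\dots,a_r)\neq0$ and $\dim\sum_{k\ge0}a_k\mathcal U>\dim\mathcal U$ for every subspace $0\neq\mathcal U\neq\C^d$. It is \emph{skew} if there is an invertible $b$ with $(ba_k)^t=-\theta_kba_k$ for all $k\ge0$.
\item A point of $\C$ is \emph{regular} if on a disc around it there are holomorphic algebraic families of atoms $a^1(z),\dots,a^J(z)$, each skew everywhere or nowhere, with the following property. For each $z$, left and right multiplication by invertible matrices over $\C\langle x\rangle$ turns $(P-z)\oplus1$ into a block triangular matrix whose diagonal blocks are the $L_{a^j(z)}$ and identity matrices.
\end{enumerate}
We denote by $\Sigma$ the set of points that are not regular.
\end{definition}

The set $\Sigma$ is finite for every $P$ (Lemma \ref{lem:generic}), and it is often empty.

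\subsection*{Statement on convergence}

Let $\mu_P$ be the Brown measure of $P(\mathbf s)$, with total mass the size of the coefficients. A \emph{test function} is a real compactly supported $f\in H^2(\C)$ that is harmonic near $\Sigma$. No condition is imposed at the edge of the spectrum.

\begin{theorem}\label{Th1}
Let $\X$ satisfy Hypothesis \ref{hyp} and let $P$ be any polynomial. For a test function $f$, let $b_N(f)$ be a median of $\Tr f(P(\X))$ and set
$$Z_N(f)=\Tr f\big(P(\X)\big)-b_N(f).$$
Then $(Z_N(f))_f$ converges in finite-dimensional distributions to a centered Gaussian process $(Z(f))_f$, whose covariance depends only on $P$ and on the parameters of $\X$. Moreover $b_N(f)=N\int f\,d\mu_P+O(N^\varepsilon)$ for every $\varepsilon>0$.
\end{theorem}

Two points are left open. We do not treat functions that fail to be harmonic near $\Sigma$. We also do not prove uniform integrability, which would allow one to replace the median by the mean.

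\subsection*{Description of the covariance}

For an atom $a$ we set
$$\gamma_k=\begin{pmatrix}0&a_k\\a_k^*&0\end{pmatrix},\quad H_a(x)=\gamma_0\otimes1+\sum_k\gamma_k\otimes x_k,\quad\cS(\rho)=\sum_k\gamma_k\rho\gamma_k.$$
For a matrix $\zeta$ with $\Im\zeta>0$, the Dyson equation
\begin{equation}\label{eq:dyson}
m^{-1}=\gamma_0-\zeta-\cS(m)
\end{equation}
has a unique solution with $\Im m>0$, namely $m=(\mathrm{id}\otimes\tau)(H_a(\mathbf s)-\zeta)^{-1}$, where $\tau$ is the trace of the semicircular system \cite{HRS}. We show below that the solution at $\zeta=i\eta$ has a limit $m_a$ as $\eta\downarrow0$. For two atoms $a,a'$, with $m=m_a$ and $m'=m_{a'}$, let
$$\cT_{a,a'}(\rho)=\sum_km\gamma_k\rho\gamma_k'm',\qquad c_k=\Tr(m\gamma_k),\qquad c_{kl}=\Tr(m\gamma_km\gamma_l),$$
and define
\begin{align}\label{eq:kernel}
\mathcal K(a,a')={}&-\frac14\log|\det(1-\cT_{a,a'})|-\frac14\log|\det(1-\cT_{a,\bar a'})|\notag\\
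&+\frac14\sum_{k,l}\big(\omega_{kl}-(1+\theta_k)\delta_{kl}\big)c_kc_l'\\
&+\frac18\sum_{k,l,k',l'}k_4(k,l,k',l')\,c_{kl}c'_{k'l'}.\notag
\end{align}

\begin{theorem}\label{Th2}
For any choice of the local factorizations of Definition \ref{def:atom}, the kernel $\mathcal K(z,z')=\sum_{j,j'}\mathcal K(a^j(z),a^{j'}(z'))$ is locally square integrable on $(\C\setminus\Sigma)^2$, and
$$\E[Z(f)Z(g)]=\frac1{4\pi^2}\iint\Delta f(z)\,\Delta g(z')\,\mathcal K(z,z')\,d^2z\,d^2z'.$$
\end{theorem}

\begin{example}
\begin{enumerate}
\item Let $P=Y$ be an i.i.d.\ matrix with entries $y/\sqrt N$, where $\E|y|^2=1$ and $\E y^2=0$. Then $\Sigma=\emptyset$, and for $z,z'$ in the unit disc
$$\mathcal K(z,z')=-\tfrac12\log|z-z'|+\tfrac14(\E|y|^4-2)(1-|z|^2)(1-|z'|^2).$$
For real $y$ one adds $-\frac12\log|z-\bar z'|$ and replaces $2$ by $3$. These are the covariances of \cite{RV,CES1,CES2}.
\item For $P=Y^2+Y^*$, the pencil $\left(\begin{smallmatrix}Y^*-z&Y\\Y&-1\end{smallmatrix}\right)$ is a non-skew atom for all $z$, so $\Sigma=\emptyset$. For a product $Y_1Y_2$ one has $\Sigma\subset\{0\}$.
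\item In contrast with \cite{MMPS}, arbitrary bounded deterministic matrices cannot be allowed. Add to the nilpotent Jordan block of size $N$ the corner entry $x_{1,12}/\sqrt N$. The result is a polynomial in $X_1$ and deterministic matrices, with characteristic polynomial $z^N-x_{1,12}/\sqrt N$. If $f=\log|z|$ near the unit circle and $x_{1,12}$ is Gaussian, the limiting fluctuation is $\log|x_{1,12}|$, which is not Gaussian.
\end{enumerate}
\end{example}

\section{Regularization of the determinant}\label{Sec:reg}

\subsection{General scheme}

If $U$ is an invertible matrix over $\C\langle x\rangle$, the polynomial $\det U(\mathbf Y)$ in $\mathbf Y\in M_N^r$ has no zero, so it equals $\det U(0)^N$. Near a regular point we therefore have, for all $N$ and all $\mathbf Y\in M_N^r$,
\begin{equation}\label{eq:fact}
\det(P(\mathbf Y)-z)=c(z)^N\prod_j\det L_{a^j(z)}(\mathbf Y),\qquad c(z)\ne0.
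\end{equation}
With $\varphi=\Delta f/2\pi\in L^2$, Girko's formula reads
$$\Tr f(P(\X))=\int\varphi(z)\log|\det(P(\X)-z)|\,d^2z.$$
We cut $\varphi$ into finitely many pieces. Then $\Tr f(P(\X))$ is a constant plus a finite sum of terms $\int_\D\varphi F_0$, where
$$F_\eta(z)=\tfrac12\log\det(L^*L+\eta^2)=\tfrac12\log|\det(H-i\eta)|,$$
$L=L_{a(z)}(\X)$ and $H=H_{a(z)}(\X)$. Here $a(z)$ is one of the families of Definition \ref{def:atom}, defined near a closed disc $\D'$ whose interior contains the closed disc $\D$. From now on atoms are taken from these finitely many compact families and from their conjugates, and all estimates are uniform over them.

We fix exponents $1\ll C_1\ll C_2\ll1/\varepsilon_0$, in this order, and set
$$\Lambda=N^{\varepsilon_0},\qquad\eta_-=\frac1{N\Lambda},\qquad t_*=\Lambda^{-C_1},\qquad\eta_+=\Lambda^{-C_2},$$
with $t_*$ rounded so that $Nt_*$ is an integer. The exponents denoted by $C$ and $c$ do not depend on these choices. The section is devoted to the two following lemmas.

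\begin{lemma}\label{lem:small}
The integral $\int_\D|\varphi|\,(F_{\eta_-}-F_0)$ tends to zero in probability.
\end{lemma}

\begin{lemma}\label{lem:inter}
The variance of $\int_\D\varphi\,(F_{\eta_+}-F_{\eta_-})$ tends to zero.
\end{lemma}

The second lemma holds because the integrands at two generic points are almost uncorrelated. After three preparatory subsections, the two lemmas are proved in Sections \ref{Sec:small} and \ref{Sec:inter}.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-p})$ for all $p$. We write $A\prec B$ if $|A|\le N^\varepsilon B$ w.o.p.\ for every $\varepsilon>0$. The variables to which we apply this notation have polynomially bounded moments, so it passes to expectations. We use freely that $\|X_k\|\le C$ w.o.p. A matrix $Z$ in $M_{2d}\otimes M_N$ has blocks $Z_{ij}\in M_{2d}$, and $\av Z=N^{-1}\sum_iZ_{ii}$. Its corner $(Z_{ij})_{i,j\le n}$ is denoted by $Z_{[n]}$, and $\cF_n$ is the $\sigma$-field of the $w_{ij}$ with $i,j\le n$. Finally $G(\zeta)=(H-\zeta)^{-1}$.

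\subsection{The algebraic analysis}

A \emph{morphism} from $a'$ to $a$ is a pair $(S,T)$ with $a_kS=Ta_k'$ for all $k\ge0$. We write $a\sim a'$ if there is one with $S$ and $T$ invertible. If $a$ is an atom, then so are $a^*$, $a^t$ and $\bar a$, by passing to orthogonal complements, and $a_1,\dots,a_r$ have no common kernel.

We use Schur's lemma in the following form: \emph{a morphism of atoms with $S\ne0$ is invertible, and it is unique up to a scalar.} Indeed $\operatorname{rk}T\ge\dim\sum_{k\ge0}a_k\operatorname{ran}S\ge\operatorname{rk}S$. A non-zero kernel of $S$ would give $\dim\ker T>\dim\ker S$, a contradiction. So $S$ is injective and the two ranks are equal, which forces $S$ to be onto. Uniqueness follows by subtracting an eigenvalue.

\begin{lemma}\label{lem:generic}
The set $\Sigma$ is finite. For each atom $b$, we have $a(z)\sim b$ for finitely many $z$ only. For almost every $z$, $a(z)$ is equivalent neither to $a(z)^*$ nor to $\overline{a(z)}$.
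\end{lemma}

\begin{proof}
Elementary operations turn $(P-z)\oplus1$ into a pencil $A_0(z)+\sum A_kx_k$, with $A_0$ affine in $z$ and invertible off $\mathrm{sp}\,P(0)$. Put the tuple $(A_0^{-1}A_k)$ in block triangular form with irreducible diagonal blocks, over the algebraic closure of $\C(z)$. By Burnside's theorem, irreducibility is the non-vanishing of a minor. So off a finite set the blocks are locally holomorphic, and the non-zero ones give atoms. By Schur's lemma, being skew means that a linear system in $b$ has a non-zero solution. This holds identically or at finitely many points. Hence $\Sigma$ is finite.

Discard the eigenvalues of $P(0)$, so that $a_0(z)$ is invertible by \eqref{eq:fact}. If $a(z)\sim b$, the matrices $b_k'=b_0^{-1}b_k$ have no common kernel, so $\sum b_k'\otimes\overline{b_k'}$ has an eigenvalue $\alpha\ne0$. Then $\det L_b(\mathbf Y)=0$ for $Y_k=-\overline{b_k'}/\alpha$, and $z$ is an eigenvalue of the fixed matrix $P(\mathbf Y)$.

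The last exceptional set is semialgebraic, so if it is not null, one of the two equivalences holds on a disc. There the traces of all words in the $a_0(z)^{-1}a_k(z)$ are both holomorphic and antiholomorphic, hence constant. These traces determine an irreducible tuple up to similarity, which contradicts the second assertion.
\end{proof}

Let $m$ solve \eqref{eq:dyson} at $\zeta=i\eta$, and put $v=\Im m$, $y=\eta+\cS(v)$ and $\lambda=\Tr v$. Then $v=mym^*=m^*ym$. With $J=\diag(1,-1)$ we have $JHJ=-H$, so $JmJ=-m^*$ and $v=\diag(v_1,v_2)$. Also $\Tr v_1=\Tr v_2$, because $L^*L$ and $LL^*$ have the same distribution.

\begin{lemma}\label{lem:dyson}
For $0<\eta\le1$, the matrices $m$ and $m^{-1}$ are bounded, and $v$, $\cS(v)$ and $y$ lie between $c\lambda$ and $C\lambda$. The limit $m_a$ exists and is semialgebraic in $a$.
\end{lemma}

\begin{proof}
The matrix $U=v^{-1/2}my^{1/2}$ is unitary, and the matrices $R_k=v^{-1/2}m\gamma_kv^{1/2}$ satisfy $\sum R_kR_k^*\le1$. Equation \eqref{eq:dyson} gives
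$$y^{-1/2}(\gamma_0-i\eta)v^{1/2}=U^*\Big(1+\sum R_k^2\Big).$$
Since $\eta\|y^{-1/2}v^{1/2}\|\le1$, we get $y\ge c\sum_{k\ge0}\gamma_kv\gamma_k$.

Let $\rho>0$ have eigenvalues $\rho_1\ge\dots\ge\rho_d$. By the definition of an atom and compactness of the Grassmannian, the $i$-th eigenvalue of $\sum_{k\ge0}a_k\rho a_k^*$ is at least $c\rho_{\max(i-1,1)}$. Applying this to $a$ and $a^*$, we obtain
$$\det y\ge c\det v\prod_{i=1,2}\|v_i\|\,\|v_i^{-1}\|.$$
On the other hand, consider the action $-\log|\det m|+\frac12\Re\Tr m\cS(m)$, which is also used in \cite{CKMYZ}. Differentiating \eqref{eq:dyson} shows that its derivative in $\eta$ is $\lambda>0$. As $|\Tr m\cS(m)|=|\Tr\sum R_k^2|\le2d$, it follows that $\det v/\det y=|\det m|^2\ge c$.

So $v_1$ and $v_2$ have bounded condition numbers. Hence $v\asymp\lambda$ and $\cS(v)\asymp\lambda$, and $\det y\le C\det v$ gives $y\asymp\lambda$. The bounds on $m=v^{1/2}Uy^{-1/2}$ follow. Finally $m$ is semialgebraic in $(a,\eta)$, and a bounded semialgebraic function of one variable has a limit.
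\end{proof}

We write $m_+=m_a$ and $m_-=m_a^*$. As a pencil, $H_a$ is the direct sum of $a^*$ and $a$, which act on the first and on the second block of the domain.

\begin{lemma}\label{lem:fixed}
Let $\sigma,\sigma'$ be signs, and assume that
$$\rho=\sum_km_\sigma\gamma_k\rho\gamma_k'(m'_{\sigma'})^*.$$
Then $\rho=Sp$, where $p=\lim_{\eta\downarrow0}v'/\lambda'$ is positive definite and block diagonal, and
$$\gamma_kS=T\gamma_k'\quad(k\ge0),\qquad T=m_\sigma^{-1}Sm'_{\sigma'}.$$
In particular the blocks of $S$ between inequivalent atoms vanish.
\end{lemma}

\begin{proof}
Put $A_k=m_\sigma\gamma_k$, $A_k'=m'_{\sigma'}\gamma'_k$, $q=\lim y/\lambda>0$ and $S=\rho p^{-1}$. The relations $v=mym^*=m^*ym$ give $\sum A_k^*qA_k\le q$ and $\sum A_k'pA_k'^*\le p$. Hence
$$\sum_k\|q^{1/2}(A_kS-SA_k')p^{1/2}\|_\HS^2\le2\Tr q\rho S^*-2\Re\sum_k\Tr qA_k\rho A_k'^*S^*=0.$$
So $A_kS=SA_k'$ for $k\ge1$. It also holds for $k=0$, since $A_0=1+\sum A_k^2$ by \eqref{eq:dyson}.
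\end{proof}

By Lemma \ref{lem:dyson}, $\Im m_a$ is positive definite or zero. We call $a$ \emph{inner} in the first case. We call it \emph{outer} if $\Im m_a=0$ and $\cT_{a,a}$ has spectral radius less than $1$. The next lemma is close to the equality of the spectrum and of the support of the Brown measure proved in \cite{CKMYZ}.

\begin{lemma}\label{lem:critical}
For almost every $z$, the atom $a(z)$ is inner or outer.
\end{lemma}

\begin{proof}
The spectral radius of $\cT_{a,a'}$ is less than $1$ for $\eta>0$, because then $\sum R_kR_k^*<1$. So it is at most $1$ for $\eta=0$. If the lemma fails, semialgebraicity gives a disc on which $m_{a(z)}$ is continuous and Hermitian, $a\not\sim a^*$, and $\cT_{a,a}$ has spectral radius $1$. There
$$m_a=\begin{pmatrix}0&n^*\\n&0\end{pmatrix},\qquad n^{-1}=a_0-\sum a_kna_k.$$
A non-zero solution of the linearized equation $\rho=\sum na_k\rho a_kn$ would give $a\sim a^*$ by Lemma \ref{lem:fixed}. So $n(z)$ is holomorphic, by the implicit function theorem.

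The map $\cT_{a,a}$ is completely positive, and its restrictions to the two diagonal blocks are adjoint up to similarity. By the Perron--Frobenius theorem, the function
$$\det\Big(1-\sum_kn(z)a_k(z)\otimes\overline{n(z')a_k(z')}\Big)$$
vanishes for $z=z'$. It is holomorphic in $(z,\bar z')$, so it vanishes identically. Lemma \ref{lem:fixed} gives $a(z)\sim a(z')$ for all $z,z'$ in the disc, which contradicts Lemma \ref{lem:generic}.
\end{proof}

For an outer atom let $\kappa(a)=\|\sum_{n\ge0}(\cT_{a,a}^*)^n(1)\|$. For two inner atoms, consider $H_a\oplus H_{a'}$ with the solution $m_a\oplus m_{a'}$, and the four maps $\rho\mapsto\rho-m_\sigma\cS(\rho)m_{\sigma'}^*$ of this sum. Let $1/\kappa(a,a')$ be the minimum of their non-zero singular values and of $\inf_{\eta\le1}\min(\lambda,\lambda')$.

\begin{definition}
A point $z$ is \emph{good} if $a=a(z)$ is outer with $\kappa(a)\le\Lambda$, or if it is inner with $a\not\sim a^*$, $a\not\sim\bar a$ and $\kappa(a,\bar a)\le\Lambda$. A pair of good points, with atoms $a$ and $a'$, is \emph{good} if $a$ is equivalent to none of $a',a'^*,a'^t,\bar a'$ and, when both atoms are inner, $\kappa(a,a')$ and $\kappa(a,\bar a')$ are at most $\Lambda$.
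\end{definition}

An almost everywhere finite semialgebraic function on a bounded set is almost everywhere at most $1/|q|$ for some polynomial $q\neq0$, because it satisfies a polynomial equation. With Lemmas \ref{lem:generic} and \ref{lem:critical} this gives
\begin{equation}\label{eq:bad}
\mathrm{Leb}\{\text{bad points}\}+\mathrm{Leb}\{\text{bad pairs}\}\le C\Lambda^{-c}.
\end{equation}

\subsection{Resolvent estimates}

We use the standard bound for quadratic forms in independent centered variables with bounded moments: the $L^p$ norm of the centered form is at most $C_p$ times the Hilbert--Schmidt norm of its coefficients.

The first lemma is classical. In it, $H$ and $H'$ are self-adjoint pencils in a family satisfying Hypothesis \ref{hyp}, except that the covariance of $w_{12}$ is arbitrary. Accordingly $\cS(\rho)=N\E[H_{12}\rho H_{21}]$ and $\cS^\times(\rho)=N\E[H_{12}\rho H'_{21}]$.

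\begin{lemma}\label{lem:global}
Let $A\ge2$, let $\|\zeta\|,\|\zeta'\|\le A$, and assume that each of $\Im\zeta,\Im\zeta'$ is at least $1/A$ or at most $-1/A$. Put $G=(H-\zeta)^{-1}$ and $G'=(H'-\zeta')^{-1}$. For $\|b\|\le1$, up to errors whose $L^p$ norm is at most $C_pA^CN^{-1/2}$, we have $G_{ij}=\delta_{ij}m$ and $\av{GbG'}=\psi$, where $\psi$ is a deterministic solution of
$$\psi=m\big(b+\cS^\times(\psi)\big)m'.$$
\end{lemma}

\begin{proof}
Changing signs, we may assume $\Im\zeta,\Im\zeta'>0$. We omit the factors $A^C$. Removing a row and a column changes $\av G$ by $O(1/N)$, so $\av G-\E\av G=O(N^{-1/2})$ by Azuma's inequality. The Schur complement formula then gives $G_{ij}=\delta_{ij}\tilde m+O(N^{-1/2})$, where $\tilde m=(\gamma_0-\zeta-\cS(\E\av G))^{-1}$. Thus $\tilde m$ solves \eqref{eq:dyson} at $\zeta+\cS(\E\av G-\tilde m)=\zeta+O(N^{-1/2})$. By uniqueness and the resolvent identity, $\tilde m=m+O(N^{-1/2})$.

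For the second claim, apply the first one to $H\oplus H'$ at the point $\left(\begin{smallmatrix}\zeta&b/A\\0&\zeta'\end{smallmatrix}\right)$. The solution of \eqref{eq:dyson} is upper triangular, and we read its upper right block.
\end{proof}

The next proposition holds uniformly across the edge. It is proved by a discrete version of the method of random characteristics (see \cite{vSW}), in which time is the size of a corner.

\begin{proposition}\label{prop:local}
Let $N^{-3}\le\eta\le1$ and $U_\eta(a)=\frac12(\Tr\otimes\tau)\log|H_a(\mathbf s)-i\eta|$.
\begin{enumerate}
\item The entries of $|G(i\eta)|$ and of $G(i\eta)$ are $\prec1+(N\eta)^{-1}$.
\item We have $F_\eta-NU_\eta\prec1$.
\item If $\lambda\ge1/\Lambda$ and $\eta\ge\Lambda^2/N$, then for $n\le N$, w.o.p.
$$\E[\Im G(i\eta)\mid\cF_n]_{[n]}\le\Lambda^C\Im\big(H_{[n]}-i(\eta+1-\tfrac nN)\big)^{-1}.$$
\end{enumerate}
\end{proposition}

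\begin{proof}
The resolvent identity shows that, when $\Im\zeta\asymp y$ and $\Im\zeta'\asymp y'$ for scalars $y,y'$,
\begin{equation}\label{eq:compare}
\Im G(\zeta')\le C\frac{y'}y\Big(1+\frac{\|\zeta-\zeta'\|}{y'}\Big)^2\Im G(\zeta).
\end{equation}
Let $K=N^\varepsilon$, and take first $\eta\le N^3$ such that $N\eta\lambda\ge K$. For $\eta\ge1$ we have $v\asymp1/\eta$. So in all cases $v\asymp\cS(v)\asymp\lambda$ and $\|m\|\le C/(1+\eta)$. Put
$$\zeta_n^\circ=i\eta+(1-\tfrac nN)\cS(m),\quad y_n=\eta+(1-\tfrac nN)\lambda,\quad\psi_n^2=\frac\lambda{Ny_n}+\frac1N,$$
so that $\Im\zeta^\circ_n\asymp y_n$. Starting from $\zeta_0=\zeta^\circ_0$, define adapted processes by
\begin{gather*}
G_n=(H_{[n]}-\zeta_n)^{-1},\qquad g_n=\frac1N\sum_{i\le n}(G_n)_{ii},\\
\hat m_n=(\gamma_0-\zeta_n-\cS(g_n))^{-1},\qquad\zeta_{n+1}=\zeta_n-\frac1N\cS(\hat m_n).
\end{gather*}
With $\mathcal M_n=g_n-N^{-1}\sum_{l<n}\hat m_l$ we have $\hat m_n^{-1}=m^{-1}-\cS(\mathcal M_n)$. We stop when $\|\mathcal M_n\|$ exceeds $K^{1/2}/(Ny_n)$, a quantity which is $o(\lambda)$. Before that time,
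\begin{equation}\label{eq:stop}
\begin{gathered}
\|\hat m_n-m\|+\|g_n-\tfrac nNm\|\le\frac{CK^{1/2}}{Ny_n},\\
\|\zeta_{n+1}-\zeta^\circ_{n+1}\|\le\frac{CK^{1/2}\log N}{N\lambda}=o(\eta).
\end{gathered}
\end{equation}

\emph{One step.} We work conditionally on $\cF_n$, we measure errors in $L^p$, and we drop the index of $y_n,\psi_n,\hat m_n$. Let $G=(H_{[n]}-\zeta_{n+1})^{-1}$. Then $\|G\|\le C/y$, and $\|G\|_\HS^2\le CN\lambda/y$ by \eqref{eq:compare} and \eqref{eq:stop}. Hence
$$N\av G=Ng_n-\av{G\cS(\hat m)G}+O(\psi^2/y).$$
Let $h$ be the new column and $S$ the Schur complement of the new index. Then $S=\hat m^{-1}-Z+O(\psi^2)$, where $Z=O(\psi)$ is centered. Since $\psi\le CK^{-1/2}$ and $\|S^{-1}\|\le CN$, we may expand $S^{-1}$ around $\hat m$. The block inversion formula gives
$$Ng_{n+1}=N\av G+S^{-1}+\mathcal Q(S^{-1}),\qquad\mathcal Q(b)=\sum_{j\le n}(Ghbh^*G)_{jj}.$$
The quadratic form $\mathcal Q(b)$ has mean $\av{G\cS(b)G}=O(1/y)$ and fluctuations $O(\|G\|\|G\|_\HS/N)=O(\psi/y)$. Therefore
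$$\mathcal M_{n+1}-\mathcal M_n=O\Big(\frac\psi{Ny}\Big),\qquad\E[\mathcal M_{n+1}-\mathcal M_n\mid\cF_n]=O\Big(\frac{\psi^2}{Ny}\Big).$$
As $Ny_l$ decreases by $\lambda$ at each step, $\sum_{l<n}\psi_l^2(Ny_l)^{-j}\le C(Ny_n)^{-j}$ for $j=1,2$. By Burkholder's inequality the stopped process is $O(1/(Ny_n))$ in every $L^p$. So w.o.p.\ it is never stopped.

\emph{Proof of (1) and (2).} At time $N$, \eqref{eq:stop} and the resolvent identity give $\|\av{G(i\eta)}-m\|\le K/(N\eta)$ w.o.p. For $\eta\le1$ we have $y_n\le C\lambda$, so $\psi_n\le C\lambda K^{-1/2}$. The last step then gives $\Im G(\zeta_N)_{NN}=\Im S^{-1}\le C\lambda$. By \eqref{eq:compare} and exchangeability, $\Im G(i\eta)_{ii}\le C\lambda$ for all $i$.

The quantities $\eta\lambda$ and $\eta\Im G(i\eta)$ increase with $\eta$. So below the solution of $N\eta\lambda=K$, both $\lambda$ and $\Im G(i\eta)_{ii}$ are at most $CK/(N\eta)$. Now $|G(i\eta)|$ is bounded by $C$ plus a constant times the sum of the $\Im G(2^ji\eta)$ with $2^j\eta\le1$. Together with the Cauchy--Schwarz inequality this gives (1). We also have $\Tr\Im(\av{G(i\eta)}-m)\prec(N\eta)^{-1}$ for all $\eta\le N^3$, and (2) follows by integrating from $\eta$ to $N^3$.

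\emph{Proof of (3).} Take $K=\Lambda$. Let $q$ be an $\cF_n$-measurable vector supported on the corner, and put $I_l=\Im\langle q,G_lq\rangle$ for $l\ge n$. In the step from $l$ to $l+1$ we have $\|Gq\|^2+\|G^*q\|^2\le CI_l/y_l$ and
$$\langle q,G_{l+1}q\rangle=\langle q,Gq\rangle+\langle q,GhS^{-1}h^*Gq\rangle.$$
The terms $N^{-1}\langle q,G\cS(\hat m)Gq\rangle$ cancel in the mean, as above. So before the stopping time
$$\E[I_{l+1}\mid\cF_l]\le\Big(1+\frac{C\psi_l}{Ny_l}+\frac C{(Ny_l)^2}\Big)I_l.$$
The corrections sum to $O(K^{-1/2})$. Hence the left side of (3) is w.o.p.\ at most $C\Im G_n+N^{-10}$, and we conclude with \eqref{eq:compare}.
\end{proof}

\subsection{Almost null vectors}\label{Sec:null}

Fix $n\ge0$ and condition on $\cF_n$. A pencil in $\X$ can then be written $L=L_0+\sum_\alpha A_\alpha\xi_\alpha$, with $L_0$ deterministic and $\xi_\alpha$ real, centered and orthonormal. Its free model is
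$$L_\fr=L_0\otimes1+\sum_\alpha A_\alpha\otimes(l_\alpha+l_\alpha^*),$$
where the $l_\alpha$ are creation operators on a full Fock space, so that $l_\alpha^*l_\beta=\delta_{\alpha\beta}$.

We use the following special case of \cite[Theorem 2.10]{BBvH} and \cite[Theorem 2.6]{BvH}. Let $Z=Z_0+\sum_eZ_e$ be self-adjoint of size $O(N)$, with $Z_0$ deterministic and $Z_e$ independent and centered. Assume that $\|Z_e\|\le CN^{-2/5}$, that $\|\E(Z-Z_0)^2\|\le C$, and that the covariance matrix of the entries has norm at most $C/N$. Then w.o.p.
\begin{equation}\label{eq:bvh}
\mathrm{sp}\,Z\subset\mathrm{sp}\,Z_\fr+[-N^{-1/8},N^{-1/8}].
\end{equation}
This applies to our self-adjoint pencils, since truncating $w_{ij}$ at $N^{1/10}$ and recentering has a negligible effect.

\begin{lemma}\label{lem:transfer}
Let $L$ be a pencil with bounded coefficients, let $B$ be self-adjoint and $\cF_n$-measurable with $\|B\|\le3$, and let $N^{-1/50}\le\delta\le1$. Then w.o.p.\ the inequality $B\le\delta^{-2}L_\fr^*L_\fr$ implies $B\le\delta+\delta^{-2}L^*L$.
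\end{lemma}

\begin{proof}
For $\alpha\in[\delta,4]$, the Schur complement of $\left(\begin{smallmatrix}\alpha-B&L^*\\L&-\delta^2\end{smallmatrix}\right)$ is $\alpha-B+\delta^{-2}L^*L$. In the free model it is at least $\delta$, so the inverse of the block matrix has norm $O(\delta^{-5})$. By \eqref{eq:bvh} on a fine grid of values of $\alpha$, the random Schur complement is invertible for all $\alpha\in[\delta,4]$. It is positive at $\alpha=4$, hence at $\alpha=\delta$.
\end{proof}

The next statement is a form of eigenstate thermalization; compare \cite{CES3,GHW}. The factorization on the Fock space used in its proof goes back to Lehner \cite{Le}.

\begin{proposition}\label{prop:orth}
\begin{enumerate}
\item If $a$ is outer and $\kappa(a)\le\Lambda$, then $H_a(\X)^2\ge\Lambda^{-C}$ w.o.p.
\item Let $a,a'$ be inner with $\kappa(a,a')\le\Lambda$, and let $H=H_a(\X)\oplus H_{a'}(\X)$, whose four blocks carry the atoms $a^*,a,a'^*,a'$. Let $t\in\{1,t_*\}$ and $n=(1-t)N$. Let $B$ be self-adjoint and $\cF_n$-measurable, with $\|B\|\le1$, and assume that its blocks between equivalent atoms vanish. Then for $N^{-1/50}\le\delta\le1$, w.o.p.
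$$\pm B\le(\Lambda/t)^C\sqrt\delta+\delta^{-2}H^2.$$
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:transfer} it suffices to treat $H_\fr=H_0+\Gamma+\Gamma^*$, where $\Gamma$ is the creation part. Let $\Pi$ be the projection on the first $n$ coordinates, and split $\av Z=\av Z_1+\av Z_2$ according to $i\le n$ or $i>n$. For every matrix $Z$,
\begin{equation}\label{eq:cov}
\Gamma^*Z\Gamma=\cS(\av Z_2)\otimes1+\cS(\av Z_1)\otimes\Pi^\perp+O(\|Z\|/N).
\end{equation}
Indeed the left side is the conditional expectation of $(H-H_0)Z(H-H_0)$. The error contains the diagonal entries and the partial transposes created by the $\theta_k$.

(1) Take $n=0$. Then $H_\fr=(1+m\Gamma)^*m^{-1}(1+m\Gamma)+O(1/N)$. The matrix $q=\sum_j(\cT^*_{a,a})^j(1)$ satisfies $\cS(mqm)=q-1$, so $\|q^{1/2}m\Gamma q^{-1/2}\|^2\le1-1/(2\Lambda)$. Hence $\|(1+m\Gamma)^{-1}\|\le\Lambda^C$, which gives the claim.

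(2) We write $\approx$ for equality up to $(\Lambda/t)^C\sqrt\delta$. Put
$$Z_\pm=\cS(m_\pm)\otimes(t\Pi+\Pi^\perp),\quad Y=\Im Z_+\ge ct/\Lambda,\quad M_\pm=(H_0-Z_\pm)^{-1}.$$
Off the corner, $M_\pm$ equals $m_\pm$. Lemma \ref{lem:global}, applied to the corner, gives $\av{M_\pm}_1=(1-t)m_\pm+O(N^{-1/3})$ w.o.p. So $\Gamma^*M_\pm\Gamma=Z_\pm+O(N^{-1/3})$, and
$$H_\fr=(1+\Gamma^*M_+)(M_+^{-1}+\Gamma)+O(N^{-1/3}).$$
It is enough to show that $\langle u,Bu\rangle\approx0$ for every unit vector $u$ with $\|H_\fr u\|\le\delta$.

We first decompose $u$. Let $V=Y^{1/2}M_-\Gamma Y^{-1/2}$ and $x=Y^{-1/2}(M_+^{-1}+\Gamma)u$. Since $M_+YM_-=\Im M_+$, both $V^*V-1$ and $(1+V^*)x$ are $O((\Lambda/t)^C\delta)$. The identity
$$\|(1+V)x\|^2=2\Re\langle x,(1+V^*)x\rangle+\langle x,(V^*V-1)x\rangle$$
gives $(1+V)x\approx0$. Set $u_-=\frac i2Y^{-1/2}x$ and $u_+=u-u_-$. Then $(M_-^{-1}+\Gamma)u_-\approx0$. Since $M_+^{-1}=M_-^{-1}-2iY$, we also get $(M_+^{-1}+\Gamma)u_+\approx0$. Thus $u_\pm\approx-M_\pm\Gamma u_\pm$.

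Fix two signs and let $\ell(A)=\langle u_{\sigma'},Au_\sigma\rangle$. Define $\rho$ and $\rho_2$ by $\ell(b\otimes1)=\Tr b\rho$ and $\ell(b\otimes\Pi^\perp)=\Tr b\rho_2$. By \eqref{eq:cov}, for every matrix $A$ of norm at most $1$,
\begin{equation}\label{eq:ell}
\ell(A)\approx\frac1N\Tr\Big[AM_\sigma\big(\cS(\rho_2)\otimes\Pi+\cS(\rho)\otimes\Pi^\perp\big)M_{\sigma'}^*\Big].
\end{equation}
The choice $A=b\otimes\Pi^\perp$ gives $\rho_2\approx tm_\sigma\cS(\rho)m_{\sigma'}^*$. The choice $A=b\otimes\Pi$ and Lemma \ref{lem:global} give $\rho-\rho_2\approx(1-t)m_\sigma\cS(\rho)m_{\sigma'}^*$. So $\rho\approx m_\sigma\cS(\rho)m_{\sigma'}^*$ and $\rho_2\approx t\rho$.

By the definition of $\kappa$, we may replace $\rho$ by an exact solution. By Lemma \ref{lem:fixed}, applied blockwise, it has the form $S\Im m_+$, with $\gamma_kS=T\gamma_k$ for $k\ge0$ and $m_\sigma T=Sm_{\sigma'}$. These relations give $H_0S=TH_0$ and $\cS(m_\sigma)S=T\cS(m_{\sigma'})$, hence $M_\sigma T=SM_{\sigma'}$. So \eqref{eq:ell} becomes
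$$\ell(B)\approx\frac1N\Tr\big[BM_\sigma TYM_{\sigma'}^*\big]=\frac1N\Tr\big[BS\Im M_+\big].$$
The matrix $\Im M_+$ is block diagonal because $JM_+J=-M_-$, and $S$ only connects equivalent atoms. So the last trace is zero. It remains to sum over the four pairs of signs.
\end{proof}

We also need to know that the entries do act on the almost null vectors. For $u,v\in\C^d\otimes\C^N$ put
$$D_k(i,j)=u_i^*a_kv_j,\qquad\mathcal V(u,v)=\frac12\sum_k\|D_k+\theta_kD_k^t\|_\HS^2.$$
Let $j_0=2$ if the family $a(z)$ is skew, and $j_0=1$ otherwise.

\begin{lemma}\label{lem:gram}
There is $c>0$ such that w.o.p.\ the following holds for all $z\in\D'$. If $u$ is a unit vector with $\|L^*u\|\le c$, then every subspace of dimension $j_0$ on which $L$ has norm at most $c$ contains a unit vector $v$ with $\mathcal V(u,v)\ge c$.
\end{lemma}

\begin{proof}
\emph{Exact null vectors.} Let $l_1,\dots,l_r$ be isometries with orthogonal ranges on a Hilbert space $\mathcal H$. Let $b$ be any tuple and assume $L_b(l+l^*)\xi=0$. Let $\mathcal U$ be the smallest subspace with $\xi\in\mathcal U\otimes\mathcal H$. We claim that
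\begin{equation}\label{eq:noexp}
\dim\sum_{k\ge0}b_k\mathcal U\le\dim\mathcal U.
\end{equation}
The equation shows that $b_0\mathcal U$ lies in $\mathcal U'=\sum_{k\ge1}b_k\mathcal U$. Choose the inner product of $\mathcal U$ so that the components of $\xi$ are orthonormal, and that of $\mathcal U'$ so that the restrictions of the $b_k$ satisfy $\sum b_kb_k^*=1$. Let $\Pi$ be the projection on the span of the components, and let $\alpha=\sum_k\|\Pi l_k\Pi\|_\HS^2$. Then
$$\dim\mathcal U'-\alpha\le\Big\|\Pi^\perp\sum_k(b_k\otimes l_k)\xi\Big\|^2=\Big\|\Pi^\perp\sum_k(b_k\otimes l_k^*)\xi\Big\|^2\le\dim\mathcal U-\alpha,$$
which proves \eqref{eq:noexp}.

The quantity $\mathcal V(u,v)$ is a polynomial in the Gram matrix of the $2d$ components of $\xi=(v,\bar u)$, so it makes sense for vectors in $\C^{2d}\otimes\mathcal H$. Take $b=a\oplus a^t$ and a null vector $\xi$ with both halves non-zero. By \eqref{eq:noexp}, $\mathcal U$ projects onto the first summand, and it meets the second one in $0$ or in $\C^d$.

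In the second case the $2d$ components are linearly independent, and $\mathcal V>0$. In the first case $\mathcal U$ and $\mathcal U'$ are the graphs of a morphism $(S,T)$ from $a$ to $a^t$, and $\bar u=Sv$. In the basis of tensor products of components of $v$, the matrix of $D_k+\theta_kD_k^t$ is then $(S^t+T)a_k$. So $\mathcal V=0$ forces $T=-S^t$. This means that $a$ is skew, and that $\bar u$ is proportional to $S_0v$ for a matrix $S_0$ depending only on $a$.

\emph{Almost null vectors.} Let $\mathcal G$ be the set of Gram matrices of exact unit null vectors, for all choices of the $l_k$. It is convex (take direct sums) and compact (take ultraproducts). For $n=0$, the creation parts $\ell_k$ of the free models of the $X_k$ satisfy $\ell_k^*\ell_l=\delta_{kl}+O(1/N)$. Let $B$ be a constant Hermitian contraction and let $\varepsilon>0$. By another ultraproduct argument, there is $\delta>0$ such that
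$$B\le\max_{\rho\in\mathcal G}\Tr B\rho+\varepsilon+\delta^{-2}(L_b)^*_\fr(L_b)_\fr$$
for large $N$. Apply Lemma \ref{lem:transfer} to a finite net of matrices $B$. By convexity, w.o.p.\ every unit vector that is sufficiently close to being null for $L_b(\X)$ has a Gram matrix as close to $\mathcal G$ as we wish. If $\mathcal G$ is empty, the same argument shows that there is no such vector.

In the skew case we choose $v$ in the given plane so that $\langle\bar u,S_0v\rangle=0$. Compactness of $\mathcal G$ now gives the lemma for one atom. It extends to a neighborhood of this atom by continuity, and $\D'$ is compact.
\end{proof}

\subsection{Proof of Lemma \ref{lem:small}}\label{Sec:small}

We denote by $s_1\le s_2\le\cdots$ the singular values of a matrix.

\begin{proposition}\label{prop:lsv}
For $0<x\le1$ we have
$$\Prob\big(s_1(L)\le x/N\big)\prec(x+N^{-1/2})^\beta,$$
with $\beta=1$ for all $z\in\D'$, and with $\beta=2$ for all good $z$.
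\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Assume Proposition \ref{prop:lsv} for the moment, and put
$$\Xi=F_{\eta_-}-F_0=\frac12\sum_i\log(1+\eta_-^2/s_i^2).$$
Proposition \ref{prop:local}(1) gives $\sum_i(s_i^2+N^{-2})^{-1}\prec N^2$. Hence $\Xi\prec1$ when $s_1\ge N^{-2}$, and $\Xi\prec1/\Lambda$ when $s_1\ge\Lambda^{-1/2}/N$. By Proposition \ref{prop:lsv},
$$\E\big[\Xi\,1_{s_1\ge N^{-2}}\big]\prec\Lambda^{-1/2}.$$

On the set where $s_1<N^{-2}$ we use subharmonicity in $z$. The function $W=\E F_{\eta_-}$ is subharmonic on $\D'$, since $\det(L^*L+\eta^2)$ is a sum of squared moduli of holomorphic functions. We have $|W|\le CN\log N$ and $\Delta W\le N^C$. So the measure $\mu=\Delta W/2\pi$ has mass $O(N\log N)$ on a fixed neighborhood of $\D$. Let $\varepsilon>0$. By Proposition \ref{prop:local}(2) and a net argument, w.o.p.\ the function $\Upsilon=W+N^\varepsilon-F_0$ satisfies $\Xi\le\Upsilon\le\Xi+2N^\varepsilon$ on all of $\D'$. In particular it is non-negative.

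Put $M=N^{1/2+2\varepsilon}$ and fix a small dyadic number $\varrho_0$. For $z\in\D$, let $\varrho(z)$ be the largest dyadic $\varrho\le\varrho_0$ with $\mu(B(z,4\varrho))\le M$. It is at least $N^{-C}$. For each $\varrho$ choose a maximal $\varrho$-separated subset of $\{z:\varrho(z)=\varrho\}$. If $\varrho<\varrho_0$, the discs of radius $8\varrho$ around its points have mass at least $M$ and bounded overlap. We thus select $O(N\log^2N/M)$ deterministic points $z_i$, and the discs $B(z_i,\varrho(z_i))$ cover $\D$. By Proposition \ref{prop:lsv} with $\beta=1$, with probability tending to one we have $s_1\ge N^{-2}$, and so $\Upsilon(z_i)\le3N^\varepsilon$, at all these points.

Let $g$ be the Green function of $B(z_i,4\varrho)$, with $\varrho=\varrho(z_i)$. On this disc
$$\Upsilon=h+\sum_\zeta g(\cdot,\zeta)-\int g(\cdot,\zeta)\,d\mu(\zeta),$$
where $h\ge0$ is harmonic and the sum runs over the zeros of $\det L$. This holomorphic function is not identically zero, by \eqref{eq:fact}. At the center the integral equals $\int_0^{4\varrho}\mu(B(z_i,s))\,ds/s=O(M\log N)$. So $h(z_i)$ and $\sum_\zeta g(z_i,\zeta)$ are $O(M\log N)$, and so is the number of zeros in $B(z_i,2\varrho)$. By Harnack's inequality, on $B(z_i,\varrho)$ we have
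$$\Xi(z)\le CM\log N\,\Big(1+\log^+\frac1{\operatorname{dist}(z,\mathrm{sp}\,P(\X))}\Big).$$
The points within $N^{-10}$ of the spectrum give a negligible integral. Elsewhere $\Xi\le CM\log^2N$. Finally, by Proposition \ref{prop:lsv} and \eqref{eq:bad},
$$\E\int_\D|\varphi|\,1_{s_1<N^{-2}}\prec N^{-1}+N^{-1/2}\Lambda^{-c}.$$
The product of this bound by $M\log^2N$ tends to zero if $\varepsilon$ is small enough.
\end{proof}

We turn to Proposition \ref{prop:lsv} and start with a Gaussian lemma. Logarithmic derivatives are used for a similar purpose in \cite{Han2}.

\begin{lemma}\label{lem:gauss}
Let $\Omega$ be a centered Gaussian $\ell\times\ell$ complex matrix. Assume that, for every unit vector $u$, every subspace of dimension $j$ contains a unit vector $v$ with $\E|u^*\Omega v|^2\ge c$. Then for every deterministic $A$,
$$\Prob\big(s_j(A+\Omega)\le s\big)\le C\ell^Cs^\beta,$$
with $\beta=1$ in general, and with $\beta=2$ if $\Omega$ is circularly symmetric.
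\end{lemma}

\begin{proof}
By approximation we may take $A$ invertible, so that $S=A+\Omega$ is almost surely invertible. Write $\Omega=\sum_{l\le2\ell^2}g_lB_l$, with $g_l$ independent standard Gaussian variables, real if $\beta=1$ and complex if $\beta=2$.

Assume $s_j(S)\le s$, and let $u$ be the left singular vector of $s_1(S)$. There are a unit vector $v$ and an index $l$ with $\|Sv\|\le s$ and $|u^*B_lv|\ge c/\ell$. Hence
$$\|\partial_{g_l}S^{-1}\|=\|S^{-1}B_lS^{-1}\|\ge c\|S^{-1}\|/(\ell s).$$
So some entry $h$ of $S^{-1}$ satisfies $0\ne|\partial_{g_l}h|\ge c|h|/(\ell^2s)$. As a function of $g_l$ alone, $h$ is rational with at most $2\ell$ zeros and poles, and $g_l$ must lie within $C\ell^3s$ of one of them. A union bound concludes.
\end{proof}

We also use Yurinskii's coupling \cite[Chapter 10, Theorem 10]{Po}. A sum of independent centered vectors $\xi_e\in\mathbb R^q$ can be coupled with a Gaussian vector of the same covariance so that their distance exceeds $3\delta$ with probability at most $CB(1+|\log B|)$, where $B=q\delta^{-3}\sum_e\E|\xi_e|^3$.

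\begin{proof}[Proof of Proposition \ref{prop:lsv}]
Good outer points are covered by Proposition \ref{prop:orth}(1). In the skew case $bL$ is antisymmetric, with $b$ and $b^{-1}$ bounded by compactness, and its size is even by \eqref{eq:fact}. Its singular values come in pairs, so $s_2(L)\le Cs_1(L)$. It is thus enough to bound $\pi(x)=\Prob(Ns_{j_0}(L)\le x)$.

Fix $0<\alpha<1/300$, and let $N^{-1/2+10\alpha}\le x\le N^{-\alpha}$. We show that for every $\varepsilon>0$ and large $N$,
\begin{equation}\label{eq:chain}
\pi(N^{-\alpha}x)\le N^{\varepsilon-\beta\alpha}\,\pi(N^\varepsilon x)+N^{-10}.
\end{equation}
Iterating with $\varepsilon\ll\alpha^2$ gives $\pi(x)\le N^{C\alpha}(x+N^{-1/2})^\beta$ for all $x\le1$. This proves the proposition, as $\alpha$ is arbitrary.

Resample each off-diagonal $w_e$ independently with probability $p=x^2/N$. The new matrix $L'$ has the law of $L$, and
$$L'-L=N^{-1/2}\sum_{e,k}\chi_e(w'_{k,e}-w_{k,e})B_{k,e},$$
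where the $\chi_e$ are Bernoulli variables and $B_{k,ij}=\sqrt{\theta_k}\,a_k\otimes(E_{ij}+\theta_kE_{ji})$. We condition on $\X$. Let the columns of $U$ and $V$ be the left and right singular vectors of $L$ with $s_i\le1/N$, let $\ell$ be their number, and put $A=NU^*LV$. By Proposition \ref{prop:local}(1), $\ell\prec1$ and the entries of $U$ and $V$ are $\prec N^{-1/2}$.

Put $T_1=\max(|L^*|,1/N)$ and $T_2=\max(|L|,1/N)$. In the singular bases,
$$T_1^{-1/2}L'T_2^{-1/2}=(A\oplus1)+\mathcal E,\qquad\mathcal E=T_1^{-1/2}(L'-L)T_2^{-1/2}.$$
The diagonal entries of $T_1^{-1}$ and $T_2^{-1}$ are $\prec1$, so each summand of $\mathcal E$ has Hilbert--Schmidt norm $\prec N^{-1/2}\chi_e$. The mean of $\mathcal E$ has norm $O(Np)$. Rosenthal's inequality gives $\|\mathcal E\|\prec x$. The upper left block of $\mathcal E$ is $xZ$, where
$$Z=p^{-1/2}\sum_{e,k}\chi_e(w'_{k,e}-w_{k,e})\,U^*B_{k,e}V.$$
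Taking a Schur complement, we see that w.o.p.\ the event $Ns_{j_0}(L')\le N^{-\alpha}x$ implies $\ell\ge j_0$ and
\begin{equation}\label{eq:event}
Ns_{j_0}(L)\prec x,\qquad s_{j_0}(A/x+Z)\prec N^{-\alpha}.
\end{equation}

The third moments of the summands of $Z$ add up to $\prec(N^2p)^{-1/2}\le N^{-10\alpha}$. So $Z$ can be replaced by a Gaussian matrix, with an error $3N^{-\alpha}$, outside an event of probability $\prec N^{-7\alpha}$. The covariance of $\chi_e(w_e'-w_e)$ is at least $p$ times the identity. Hence this Gaussian matrix is the sum of
$$\Omega=\sum_{e,k}g_{k,e}\,U^*B_{k,e}V,$$
with $g_{k,e}$ standard real Gaussian variables, and of an independent matrix, on which we condition. For unit vectors $u,v$ in the ranges of $U,V$, the corresponding coefficient of $\Omega$ has variance $\mathcal V(u,v)$, up to a diagonal term $\prec1/N$. By Lemmas \ref{lem:gram} and \ref{lem:gauss}, the second event in \eqref{eq:event} has conditional probability $\prec N^{-\alpha}$. The first one depends only on $\X$, so \eqref{eq:chain} holds with $\beta=1$.

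Let now $z$ be good and inner. The pseudo-covariance of two coefficients of $\Omega$ is $\sum_k\Tr D_k(D_k'+\theta_kD_k'^t)$, up to a term $\prec1/N$. Each summand contains the inner product of a component of $v$ with a component of $u'$ or of $\bar v'$. The vectors $v,u',\bar v'$ are almost null for the atoms $a,a^*,\bar a$ respectively. By Proposition \ref{prop:orth}(2) for the pair $(a,\bar a)$, with $t=1$ and $\delta=N^{-1/50}$, these inner products are at most $\Lambda^CN^{-1/100}$. Comparing the square roots of the real covariance matrices, we couple $\Omega$ with the circularly symmetric Gaussian matrix of the same covariance, with an error $\prec\Lambda^CN^{-1/200}\le N^{-\alpha}$. Lemma \ref{lem:gauss} then gives \eqref{eq:chain} with $\beta=2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:inter}}\label{Sec:inter}

Let $R=F_{\eta_+}(z)-F_{\eta_-}(z)$, and let $R'$ be the same quantity at $z'$. Proposition \ref{prop:local}(2) gives $\Var R\prec1$ for all $z$. By \eqref{eq:bad} and the Cauchy--Schwarz inequality, it suffices to prove
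\begin{equation}\label{eq:goal}
|\Cov(R,R')|\le1/\Lambda\quad\text{for every good pair }(z,z').
\end{equation}

The differential of $R$ is $\Tr(Q\,dH)$, where
$$Q=\frac12\Big(\frac H{H^2+\eta_+^2}-\frac H{H^2+\eta_-^2}\Big).$$
It is an odd function of $H$, so its two diagonal blocks for the decomposition $\C^d\oplus\C^d$ vanish. Moreover
\begin{equation}\label{eq:Q}
H^2|Q|\le\eta_+,\quad|H|^3|Q|\le\eta_+^2,\quad|Q|\le C\Lambda^3\sum_\eta\Im G(i\eta),
\end{equation}
where the sum is over dyadic $\eta\in[\Lambda^2/N,1]$. By Proposition \ref{prop:local}(1) and a resolvent expansion, the derivatives of $R$ of order $j\le3$ in one vector $w_e$ are $O(\Lambda^CN^{-j/2})$ in every $L^p$. This stays true when $w_e$ is replaced by any value of size $\prec1$. The same bounds hold for $R_n=\E[R\mid\cF_n]$, whose differential is given by $Q_n=\E[Q\mid\cF_n]_{[n]}$.

Let $z$ be good and inner, and put $t_n=1-(n-1)/N$. By \eqref{eq:Q} and Proposition \ref{prop:local}(3), w.o.p.
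$$\pm Q_n\le\mathcal P_n:=\Lambda^C\sum_\eta\Im\big(H_{[n]}-i(\eta+t_n)\big)^{-1}.$$
We have $\|\mathcal P_n\|\le\Lambda^C/t_n$ and $\|H_{[n]}^2\mathcal P_n\|\le\Lambda^C$. Interlacing and Proposition \ref{prop:local}(1) give $\Tr\mathcal P_n\le\Lambda^CN$. Since $Q_n=\mathcal P_n^{1/2}A\mathcal P_n^{1/2}$ with $\|A\|\le1$, we get w.o.p.
\begin{equation}\label{eq:Qn}
\|Q_n\|\le\frac{\Lambda^C}{t_n},\qquad\|Q_n\|_\HS^2\le\frac{\Lambda^CN}{t_n},\qquad\|H_{[n]}Q_n\|_\HS^2\le\Lambda^CN.
\end{equation}

\subsubsection{Contribution from the first rows}

By the trapezoidal rule, the increment of $R_n$ between two values of $w_e$ is given by the average of the gradients at these two values, up to $O(\Lambda^CN^{-3/2})$. So the Efron--Stein inequality gives
\begin{equation}\label{eq:poinc}
\Var R_n\prec\frac1N\E\|Q_n\|_\HS^2+\frac{\Lambda^C}N.
\end{equation}
If $z$ is good and outer, then $\|Q\|\le\Lambda^C\eta_+^2$ w.o.p.\ by Proposition \ref{prop:orth}(1). Then \eqref{eq:poinc} with $n=N$ implies \eqref{eq:goal}. We may thus assume that both atoms are inner.

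Let $n_*=(1-t_*)N$ and $B=Q_{n_*}\oplus0$, so that $\E\|Q_{n_*}\|_\HS^2=\E\Tr BQ$. The matrix $B$ is $\cF_{n_*}$-measurable, and it only connects the inequivalent atoms $a$ and $a^*$. We apply Proposition \ref{prop:orth}(2) to the pair $(a,\bar a)$, with $B$ placed in the first summand, $t=t_*$ and $\delta=\eta_+^{1/4}$. This gives w.o.p.
$$|\Tr BQ|\le\|B\|\Big((\Lambda/t_*)^C\sqrt\delta\,\Tr|Q|+\delta^{-2}\Tr H^2|Q|\Big).$$
With \eqref{eq:Q}, \eqref{eq:Qn} and \eqref{eq:poinc} we obtain
\begin{equation}\label{eq:first}
\Var R_{n_*}\le(\Lambda/t_*)^C\eta_+^{1/8}.
\end{equation}

\subsubsection{Contribution from the last rows}

We use the covariance identity of Chatterjee \cite{Ch}. Let $(w_e')$ be an independent copy of the entries. Let $\X^u$ be obtained by keeping each $w_e$ with probability $u$, independently, and by replacing it by $w_e'$ otherwise. Let $\Delta_eh(\mathbf Y)$ be the value of $h$ when the entry $e$ of $\mathbf Y$ is set to $w_e$, minus its value when it is set to $w_e'$. Differentiating $\E[h(\X)h'(\X^u)]$ in $u$ gives
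\begin{equation}\label{eq:chatt}
\Cov(h,h')=\frac12\int_0^1\sum_e\E\big[\Delta_eh(\X)\,\Delta_eh'(\X^u)\big]\,du.
\end{equation}

For $n>n_*$ we apply this identity to $R_n$ and $R_n'$ conditionally on $\cF_{n-1}$, so that only row $n$ is resampled. Let $\nabla$ be the gradient in the off-diagonal entries of this row. We expand each $\Delta_e$ at $w_e=0$, average over $w_e$ and $w_e'$, and then restore the entry. Each of the two expansions changes a factor by $O(\Lambda^C/N)$, and the diagonal entry contributes $O(\Lambda^C/N)$. Hence
\begin{multline}\label{eq:row}
\E\Cov(R_n,R_n'\mid\cF_{n-1})=\int_0^1\E\big[\nabla R_n(\X)\cdot\nabla R_n'(\X^u)\big]\,du\\
+O\Big(\frac{\Lambda^C}{\sqrt N}\big(\E|\nabla R_n|^2+\E|\nabla R_n'|^2\big)^{1/2}+\frac{\Lambda^C}N\Big).
\end{multline}

Let $q$ be one of the $2d$ columns of $((Q_n)_{jn})_{j<n}$. By \eqref{eq:Qn} and exchangeability of the first $n$ indices,
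$$\E\|q\|^2\le\Lambda^C/t_n,\qquad\E\|H_{[n-1]}q\|^2\le\Lambda^C.$$
For the second bound we also used that $(Q_n)_{nn}=O(\Lambda^C)$. In particular $\E|\nabla R_n|^2\le\Lambda^C/(Nt_n)$. The columns $q'$ attached to $z'$ and $\X^u$ satisfy the same bounds, and $\X$ and $\X^u$ have the same corner of size $n-1$.

The scalar product in \eqref{eq:row} is $1/N$ times the real part of a bounded number of terms $\langle q,bq'\rangle$ and $\langle q,b\bar q'\rangle$, with constant bounded matrices $b$. We apply Proposition \ref{prop:orth}(2) in dimension $n-1$ to the pairs $(a,a')$ and $(a,\bar a')$, with $t=1$ and $\delta=t_*^{1/4}$. The change of normalization modifies $H_{[n-1]}$ by $O(t_*)$ in norm. So each term has expected modulus at most
$$\Lambda^C\Big(\frac{\sqrt\delta+\delta^{-2}t_*^2}{t_n}+\delta^{-2}\Big).$$
Summing \eqref{eq:row} over the $Nt_*$ values of $n$, we get
$$\sum_{n>n_*}\big|\E\Cov(R_n,R_n'\mid\cF_{n-1})\big|\le\Lambda^C\big(t_*^{1/8}\log N+t_*^{1/2}\big).$$
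By orthogonality of martingale increments, $\Cov(R,R')$ is the sum of these terms and of $\Cov(R_{n_*},R'_{n_*})$. In view of \eqref{eq:first}, the bound \eqref{eq:goal} holds if $C_1$ is large and $C_2$ is large compared to $C_1$. This proves Lemma \ref{lem:inter}.\qed

\section{Characterization of the limit}\label{Sec:lim}

Let $\Phi$ be the sum of the terms $\int_\D\varphi F_{\eta_+}$ attached to $f$. By Lemmas \ref{lem:small} and \ref{lem:inter}, $\Tr f(P(\X))-\Phi$ is a deterministic number plus a variable that tends to zero in probability. Let $\mathcal K_\eta$ be the kernel obtained from \eqref{eq:kernel} by using the solutions of \eqref{eq:dyson} at $i\eta$.

\begin{proposition}\label{prop:clt}
Locally uniformly in $s\in\mathbb R$,
$$\E\big[(\Phi-\E\Phi)e^{is\Phi}\big]=is\,\E[e^{is\Phi}]\iint\varphi(z)\varphi(z')\mathcal K_{\eta_+}(z,z')+o(1).$$
\end{proposition}

\subsection{Asymptotic formula}

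We write $\cO(x)$ for a variable whose $L^p$ norms are at most $C_p\eta_+^{-C}x$. Since $\varepsilon_0$ is small, $\cO(N^{-1/2})$ is negligible. Let $\Psi=2F_{\eta_+}(z)$ and $G=G(i\eta_+)$. The determinant of $H-i\eta_+$ is real with constant sign, so $d\Psi=\Tr(G\,dH)$.

For $e=(i,j)$ with $i<j$, a superscript $e$ means that $w_e$ is set to zero. Lemma \ref{lem:global} and Taylor's formula give $\nabla_e\Psi^e=\cO(1/N)$ and
\begin{equation}\label{eq:taylor}
\begin{aligned}
\Psi&=\Psi^e+w_e\cdot\nabla_e\Psi^e-\tfrac1N\,w_e\cdot Aw_e+\cO(N^{-3/2}),\\
\nabla_e\Psi&=\nabla_e\Psi^e-\tfrac2NAw_e+\cO(N^{-3/2}).
\end{aligned}
\end{equation}
Here $A$ is the real symmetric matrix such that $w_e\cdot Aw_e=\sum c_{kl}x_{k,e}\bar x_{l,e}$. For a diagonal position, $\Psi=\Psi^e+N^{-1/2}\sum c_kx_{k,e}+\cO(1/N)$.

We apply \eqref{eq:chatt} to $h=e^{is\Phi}$ and $h'=\Phi$. We have $\Delta_eh=ish\Delta_e\Phi+O(|\Delta_e\Phi|^2)$ and $\sum_e\E|\Delta_e\Phi|^3=\cO(N^{-1/2})$. By bilinearity we are reduced to evaluating
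\begin{equation}\label{eq:stein}
\frac12\int_0^1\sum_e\Delta_e\Psi(\X)\,\Delta_e\Psi'(\X^u)\,du
\end{equation}
inside $\E[h\,\cdot\,]$, for any two atoms. Modifying $w_e$ changes $h$ by $\cO(1/N)$, or by $\cO(N^{-1/2})$ on the diagonal. So, with a total error $\cO(N^{-1/2})$, we may average the summand of index $e$ over the randomness at $e$, and we may also undo such an average.

For an off-diagonal position, by \eqref{eq:taylor} and up to $\cO(N^{-5/2})$, the average of $\frac12\Delta_e\Psi\Delta_e\Psi'$ is
$$\nabla_e\Psi^e\cdot\nabla_e\Psi'^e+\frac1{N^2}\Big(2\Tr AA'+\sum k_4(k,l,k',l')c_{kl}c'_{k'l'}\Big)$$
plus two terms such as $-N^{-1}\nabla_e\Psi^e\cdot\E[(w\cdot A'w)w]$. To the same precision, the average of $\nabla_e\Psi(\X)\cdot\nabla_e\Psi'(\X^u)$ is
$$\nabla_e\Psi^e\cdot\nabla_e\Psi'^e+\frac{4u}{N^2}\Tr AA'.$$
As $\int_0^14u\,du=2$, the terms $\Tr AA'$ cancel when we pass from the first expression to the second one.

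Put $D_k(i,j)=\Tr(\gamma_kG_{ij})$, so that
$$\partial\Psi/\partial w_{k,ij}=\sqrt{\theta_k/N}\,\big(D_k(j,i)+\theta_kD_k(i,j)\big).$$
The terms with third moments are negligible. Indeed $w\cdot A'w$ is unchanged when $x_{12}$ is conjugated, so $\E[(w\cdot A'w)w_k]=0$ if $\theta_k=-1$. If $\theta_k=1$, we undo the average and sum over $e$. This gives a multiple of $N^{-3/2}\sum_{i\ne j}D_k(i,j)$, which is at most $2N^{-1/2}\|D_k\|$.

The diagonal positions contribute $\sum\omega_{kl}c_kc_l'$, and we have $D_k(i,i)=c_k+\cO(N^{-1/2})$. Hence \eqref{eq:stein} can be replaced by
\begin{multline*}
\int_0^1\frac1N\sum_k\Tr\big[D_k(\X)\big(D_k'+\theta_kD_k'^t\big)(\X^u)\big]\,du\\
+\sum\big(\omega_{kl}-(1+\theta_k)\delta_{kl}\big)c_kc_l'+\frac12\sum k_4(k,l,k',l')c_{kl}c'_{k'l'}.
\end{multline*}

\subsection{Computation of the covariance}

The trace of the linear map $\rho\mapsto b\rho b'$ is $\Tr b\Tr b'$. So $N^{-1}\sum_k\Tr D_kD_k'$ is the trace of the map
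$$\rho\mapsto\sum_k\av{G\gamma_k\rho\gamma_k'G'},$$
where $G'$ is computed at $\X^u$. We apply Lemma \ref{lem:global} to the family $(\X,\X^u)$, for which $\cS^\times(\rho)=u\sum\gamma_k\rho\gamma_k'$. It shows that this map is $(1-u\cT)^{-1}\cT+\cO(N^{-1/2})$, where $\cT$ is $\cT_{a,a'}$ taken at $i\eta_+$. Its spectral radius is less than $1$, and
$$\int_0^1\Tr\big[(1-u\cT)^{-1}\cT\big]\,du=-\log\det(1-\cT).$$
Since $H_{a'}(\X^u)^t=H_{\bar a'}(\X^u)$, the matrix $\theta_kD_k'^t$ is the matrix $D_k$ of the atom $\bar a'$. This gives the second logarithm of \eqref{eq:kernel}. The quantity \eqref{eq:stein} is real, so we may take real parts. Recalling that $\Psi=2F_{\eta_+}$, we obtain Proposition \ref{prop:clt}.

It remains to let $\eta$ tend to zero. The last two terms of $\mathcal K_\eta$ are bounded and converge, by Lemma \ref{lem:dyson}. The two determinants are bounded, continuous in $\eta\in[0,1]$, and non-zero for $\eta>0$. By Lemmas \ref{lem:generic} and \ref{lem:fixed}, they are also non-zero at $\eta=0$ for almost every $(z,z')$. The infimum of their moduli over $\eta\in[0,1]$ is thus semialgebraic and almost everywhere positive. As in the proof of \eqref{eq:bad}, it is bounded below by the modulus of a non-zero polynomial, so its logarithm is square integrable. By dominated convergence, $\mathcal K_{\eta_+}$ tends to $\mathcal K$ in $L^2$.

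Proposition \ref{prop:clt} now says that the characteristic function $\chi_N$ of $\Phi-\E\Phi$ satisfies
$$\chi_N'(s)=-s\,\chi_N(s)\iint\varphi(z)\varphi(z')\mathcal K(z,z')+o(1).$$
So $\Phi-\E\Phi$ converges to a centered Gaussian variable with the announced variance. Joint convergence follows by linearity in $f$. As the limit has $0$ as its only median, we may center by the median.

Finally we estimate $b_N(f)$. Proposition \ref{prop:local}(2), and the bound $U_\eta-U_0=O(\eta)$ given by Lemma \ref{lem:dyson}, show that
$$b_N(f)=N\int\varphi(z)\Big(\log|c(z)|+\sum_jU_0(a^j(z))\Big)d^2z+O(N^\varepsilon).$$
If $U$ is invertible over $\C\langle x\rangle$, the function $\zeta\mapsto(\Tr\otimes\tau)\log|U(\zeta\mathbf s)|$ is harmonic on $\C$ with logarithmic growth, hence equal to $\log|\det U(0)|$. The Fuglede--Kadison determinant is multiplicative, and it factors over the diagonal blocks of a triangular matrix \cite{Br}. So the bracket equals $(\Tr\otimes\tau)\log|P(\mathbf s)-z|$, which is the logarithmic potential of $\mu_P$. Theorems \ref{Th1} and \ref{Th2} are proved.

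\begin{thebibliography}{99}

\bibitem{BBvH} A. Bandeira, M. Boedihardjo, R. van Handel, Matrix concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023).

\bibitem{BCDF} S. Belinschi, M. Capitaine, S. Dallaporta, M. F\'evrier, Fluctuations of the Stieltjes transform of the empirical spectral distribution of selfadjoint polynomials in Wigner and deterministic diagonal matrices, arXiv:2107.10031.

\bibitem{BSS} S. Belinschi, P. \'Sniady, R. Speicher, Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method, \emph{Linear Algebra Appl.} 537 (2018).

\bibitem{BvH} T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem{Br} L. G. Brown, Lidskii's theorem in the type II case, in \emph{Geometric methods in operator algebras}, Longman, 1986.

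\bibitem{Ch} S. Chatterjee, A new method of normal approximation, \emph{Ann. Probab.} 36 (2008).

\bibitem{CES1} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CES2} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Fluctuation around the circular law for random matrices with real entries, \emph{Electron. J. Probab.} 26 (2021).

\bibitem{CES3} G. Cipolloni, L. Erd\H os, D. Schr\"oder, Eigenstate thermalization hypothesis for Wigner matrices, \emph{Comm. Math. Phys.} 388 (2021).

\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.

\bibitem{CGH} N. Cook, A. Guionnet, J. Husson, Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).

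\bibitem{CO} N. Coston, S. O'Rourke, Gaussian fluctuations for linear eigenvalue statistics of products of independent iid random matrices, arXiv:1809.08367.

\bibitem{DMB} M. Diaz, J. Mingo, S. Belinschi, On the global fluctuations of block Gaussian matrices, arXiv:1711.07140.

\bibitem{GHW} A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

\bibitem{Han1} Y. Han, Brown measure convergence for the spectrum of polynomials in Ginibre matrices, arXiv:2606.01664.

\bibitem{Han2} Y. Han, Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints, arXiv:2611.20657.

\bibitem{HKV} J. W. Helton, I. Klep, J. Vol\v ci\v c, Factorization of noncommutative polynomials and Nullstellens\"atze for the free algebra, arXiv:1907.04328.

\bibitem{HRS} J. W. Helton, R. Rashidi Far, R. Speicher, Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints, \emph{Int. Math. Res. Not.} (2007).

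\bibitem{KKP96} A. Khorunzhy, B. Khoruzhenko, L. Pastur, Asymptotic properties of large random matrices with independent entries, \emph{J. Math. Phys.} 37 (1996).

\bibitem{KOV} P. Kopel, S. O'Rourke, V. Vu, Random matrix products: universality and least singular values, \emph{Ann. Probab.} 48 (2020).

\bibitem{Le} F. Lehner, Computing norms of free operators with matrix coefficients, \emph{Amer. J. Math.} 121 (1999).

\bibitem{MMPS} C. Male, J. Mingo, S. P\'ech\'e, R. Speicher, Joint global fluctuations of complex Wigner and deterministic matrices, arXiv:2010.02963.

\bibitem{MS06} J. Mingo, R. Speicher, Second order freeness and fluctuations of random matrices I, \emph{J. Funct. Anal.} 235 (2006).

\bibitem{OR} S. O'Rourke, D. Renfrew, Central limit theorem for linear eigenvalue statistics of elliptic random matrices, \emph{J. Theoret. Probab.} 29 (2016).

\bibitem{Po} D. Pollard, \emph{A user's guide to measure theoretic probability}, Cambridge University Press, 2002.

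\bibitem{RV} B. Rider, B. Vir\'ag, The noise in the circular law and the Gaussian free field, \emph{Int. Math. Res. Not.} (2007).

\bibitem{vSW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).

\end{thebibliography}

\end{document}
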